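\documentclass[11pt]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm,enumitem}
\usepackage[letterpaper,margin=1in]{geometry}

\newcommand\sn{\mathfrak{S}_n}
\newcommand\hchi{\hat\chi}
\newcommand\eps{\varepsilon}
\newcommand\D{\mathbf{D}}
\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\hook}{hook}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\title{Transpositions and 3-Cycles decide the Cutoff\\ of every Tensor Product Chain on Partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Tensoring with a representation of the symmetric group, then selecting an irreducible constituent in proportion to its dimension, defines a Markov chain on partitions. We find the total variation distance to stationarity, up to $o(1)$, for the chain of every irreducible representation at every time. In particular, these chains have cutoff whenever their mixing times diverge, at a time determined by the character ratios of a transposition and a 3-cycle. For reducible representations, we give a necessary and sufficient condition for cutoff. The proofs rest on new character bounds, for permutations of any support, that do not lose a constant factor per moved point.
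\end{abstract}

\section{Introduction}

A finite group carries two mutually dual families of Markov chains that are diagonalised by its character table. The first multiplies by a random element of a conjugacy class. The second, the \emph{tensor product chains} \cite{ful04,ful08,bdlt}, moves between irreducible representations. For a representation $V$ of the symmetric group $\sn$, the chain goes from the partition $\mu$ to the partition $\nu$ with probability
\[
K_V(\mu,\nu)=\frac{\dim\nu}{\dim\mu\,\dim V}\times\mbox{multiplicity of }\nu\mbox{ in }\mu\otimes V.
\]
The Plancherel measure $\pi(\nu)=(\dim\nu)^2/n!$ is stationary. So the mixing time is the power $t$ at which $V^{\otimes t}$ starts to resemble a multiple of the regular representation.

The simplest example takes $V$ to be the $n$-dimensional permutation representation, so each step removes a box and then adds one. This chain and its restriction-then-induction relatives are the main example of Pang \cite{pang}, who realises them as lumpings of chains on permutations. One purpose of such lumpings is to understand convergence rates, and that is the question we take up.

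For conjugacy class walks on $\sn$, this question led from random transpositions \cite{ds} to cutoff theorems and limit profiles for wide families of classes \cite{ott,tey26a}. Much less is known on the dual side. Fulman \cite{ful08} proved that the example above has cutoff at $\frac12n\log n$. For a general irreducible $\lambda$, Sellke \cite{sellke} found the order of magnitude of the first $t$ for which $\lambda^{\otimes t}$ contains every irreducible. Biane \cite{biane} and \'Sniady \cite{sniady} obtained limit shapes and Gaussian fluctuations for the constituents of tensor products, but their results involve finitely many character values at a time and do not control total variation. Slonim \cite{slonim} gives asymptotics of Kronecker coefficients for partitions of dimension at least $\sqrt{n!}e^{-O(\sqrt n)}$. See \cite{flt,lt} for groups of Lie type.

This paper treats all representations of $\sn$ at once. Write $r_k(\lambda)$ for the character ratio of $\lambda$ at a $k$-cycle, $C_k$ for the class of $k$-cycles, and $d_V(t)$ for the total variation distance to $\pi$ after $t$ steps from the worst starting state. The main results are:
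\begin{itemize}
\item (Section II.C, Theorem \ref{thm:irred}) uniformly over all partitions $\lambda$ of $n$ and all $t\geq2$,
\[
d_\lambda(t)=\erf\Bigg(\sqrt{\frac18\sum_{k=2}^n|C_k|\,r_k(\lambda)^{2t}}\Bigg)+o(1).
\]
If $\dim\lambda>1$, the chain has cutoff at
\begin{equation}\label{eq:tstar}
t_\lambda=\max\left\{\frac{\log n}{\log(1/|r_2(\lambda)|)},\ \frac{3\log n}{2\log(1/|r_3(\lambda)|)}\right\},
\end{equation}
with window $O(1+t_\lambda/\log n)$, whenever $t_\lambda\to\infty$.
\item (Section II.B, Theorem \ref{thm:kronecker}) the analogous formula holds for products of unequal irreducibles, under a mild condition. It comes with an asymptotic formula for the multiplicities.
\item (Section II.D, Theorem \ref{thm:general}) the chain of an arbitrary representation has cutoff if and only if a first passage time, defined from $r_2$ and $r_3$ of its constituents, is concentrated. This covers restriction-then-induction for every subgroup of $\sn$.
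\end{itemize}

The eigenvalues of $K_V$ are the character ratios of $V$. For a permutation representation these count fixed points, but for an irreducible representation they are signed sums with much cancellation, and this is the main difficulty. The bounds of \cite{roichman,rs,fs}, and the recent bound of Teyssier \cite{tey26b}, lose at least a constant factor for each point that the permutation moves. Here any loss is raised to the power $2t$. To find the profile when $t$ has order $\log n$, we can afford only $1+o(1/\log n)$ per point, for permutations of every support.

Part I/Section 2 proves bounds of this accuracy. They are uniform versions of the theorem of Vershik and Kerov \cite{vk}, which approximates the character ratio at a fixed permutation by a product of power sums in the Frobenius coordinates. (Our bounds are designed for diagrams with a row or column of length about $n^{3/4}$ or more. For diagrams with $O(\sqrt n)$ rows and columns they do not supersede \cite{tey26b}.) Part II/Section 3 applies them to the chains.

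\section{Part I: Character Estimates}

\subsection{Notation}

Throughout, $n$ exceeds a large absolute constant, and
\[
\eps:=n^{-0.001}.
\]
The numerical exponents are not optimised. In Part I, $C$ and the constants in $O(\cdot)$ are absolute unless stated otherwise. Write $(x)_k=x(x-1)\cdots(x-k+1)$.

A permutation $\sigma$ has \emph{type} $(k_1,\dots,k_m)$ if these are the lengths of its cycles other than fixed points. Its \emph{support size} is $s=k_1+\dots+k_m$. For $\lambda\vdash n$, let $\chi^\lambda$ be the character and $\hchi^\lambda=\chi^\lambda/\dim\lambda$ the character ratio. See \cite[Chap. I]{mac} for the classical formulae of Frobenius, Jacobi--Trudi and Giambelli.

The \emph{Frobenius coordinates} of $\lambda$ are $a_i=\lambda_i-i$ and $b_i=\lambda'_i-i$, where $i$ runs over the diagonal boxes. There are at most $\sqrt n$ of these boxes, and $\sum_i(a_i+b_i+1)=n$. Define
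\[
P_k=\sum_i\frac{a_i^k+b_i^k}{n^k},\qquad h=\frac{\max(\lambda_1,\lambda_1')}{n},\qquad \ell=\max(h,n^{-0.26}),\qquad q=\max(P_3,\ell^3).
\]
Then, using Cauchy--Schwarz for $P_2$,
\begin{equation}\label{eq:Pq}
\ell^3\le q\le\ell^2,\qquad P_2\le\sqrt q,\qquad P_k\le q\ell^{k-3}\quad(k\ge3).
\end{equation}

\subsection{I.A: Permutations of Small Support}

The first estimate says that a character ratio nearly factorises over cycles. Its main term involves $r_k$ and not $P_k$. This matters because rows and columns can cancel in $r_2$.

\begin{thm}[Factorisation for small support]\label{thm:small}
Let $\lambda\vdash n$.
\begin{enumerate}[label=\roman*.]
\item Suppose $\sigma$ has type $(k_1,\dots,k_m)$ and $s\le n^{0.72}$. Set
\[
\zeta=n^{-0.496}\sqrt s,\qquad E_k=\zeta\,\ell^{k-1}e^{C\eps k},\qquad \gamma=\frac{(n)_s}{\prod_j(n)_{k_j}}=e^{O(\eps s)}.
\]
Then
\[
\Big|\gamma\hchi^\lambda(\sigma)-\prod_jr_{k_j}\Big|\le\prod_j\big(|r_{k_j}|+E_{k_j}\big)-\prod_j|r_{k_j}|.
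\]
\item For $2\le k\le n^{0.72}$,
\[
\Big|\frac{(n)_k}{n^k}r_k-\sum_i\frac{a_i^k-(-b_i)^k}{n^k}\Big|\le n^{-0.2}\ell^ke^{C\eps k}.
\]
\end{enumerate}
\end{thm}

Part ii and (\ref{eq:Pq}) give
\begin{equation}\label{eq:rk}
|r_2|\le e^{O(\eps)}\sqrt q,\qquad |r_k|\le e^{O(\eps k)}q\ell^{k-3}\quad(3\le k\le n^{0.72}).
\end{equation}
Since $P_3\ge(h-1/n)^3$, part ii also shows that
\begin{equation}\label{eq:r3}
\mbox{either }q=n^{-0.78}\mbox{ or }r_3=(1+O(\eps))q.
\end{equation}

The proof writes the character as a contour integral with one variable per cycle. It then controls the interaction between the variables by the spanning tree bound from the theory of cluster expansions.

\begin{proof}
\emph{Step 1: a contour integral.} Let $c(\square)$ denote the content of a box, and set
\begin{align*}
\Phi(z)&=\prod_{\square\in\lambda}\frac{z-c(\square)+1}{z-c(\square)}=\prod_i\frac{z+b_i+1}{z-a_i},\\
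F_k(z)&=(z)_k\frac{\Phi(z)}{\Phi(z-k)}=(z)_k\prod_{u=0}^{k-1}\prod_{\square\in\lambda}\Big(1-\frac1{(z-u-c(\square))^2}\Big),\\
v_{ij}&=\frac{k_ik_j}{(z_i-z_j-k_i)(z_i-z_j+k_j)}.
\end{align*}
The generalised Frobenius formula of Rattan and \'Sniady \cite{rs} can be written as
\begin{equation}\label{eq:contour}
(n)_s\hchi^\lambda(\sigma)=\oint\cdots\oint\prod_{i<j}(1+v_{ij})\prod_{j=1}^m\frac{-F_{k_j}(z_j)\,dz_j}{2\pi\mathrm{i}\,k_j},
\end{equation}
over large, widely spaced circles about $0$ whose radii increase with $j$.

We recall a derivation, by iterating difference operators as in \cite{bc}. For $x\in\mathbb Z^N$, let $W(x)=\prod_{i<j}(x_i-x_j)/\prod_ix_i!$, read as $0$ if some $x_i<0$. Let $\D_kG(x)=\sum_iG(x_1,\dots,x_i-k,\dots,x_N)$. Frobenius' formula says that the left side of (\ref{eq:contour}) is $(\D_{k_1}\cdots\D_{k_m}W)(x)/W(x)$ at $x_i=\lambda_i+N-i$, for any $N\geq\lambda_1'$. If $G(x)=\prod_ig(x_i)$, then the residue theorem gives
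\[
\D_k(WG)(x)=W(x)G(x)\,\frac{-1}{2\pi\mathrm ik}\oint(z)_k\prod_i\frac{z-k-x_i}{z-x_i}\cdot\frac{g(z-k)}{g(z)}\,dz,
\]
where the circle encloses the $x_i$ but no pole of $g(z-k)/g(z)$. The integrand is again a product over the $x_i$, so the identity can be iterated on successively smaller circles. The ratios $g(z-k)/g(z)$ produce the factors $1+v_{ij}$, and shifting every variable by $N$ gives (\ref{eq:contour}).

The derivation also shows that the integral is $0$ for the empty diagram, because $W(x)=0$ when $\sum x_i<\binom N2$.

\emph{Step 2: connected graphs.} Expand $\prod(1+v_{ij})$ as a sum over graphs on $\{1,\dots,m\}$, and group the graphs by their connected components. Then
\begin{equation}\label{eq:cumulant}
(n)_s\hchi^\lambda(\sigma)=\sum_{\mathcal B}\prod_{B\in\mathcal B}\kappa_B,\qquad
\kappa_B=\oint\cdots\oint U_B\prod_{j\in B}\frac{-F_{k_j}(z_j)\,dz_j}{2\pi\mathrm i\,k_j}.
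\end{equation}
Here $\mathcal B$ runs over set partitions of $\{1,\dots,m\}$, and $U_B$ is the sum, over connected graphs on $B$, of the product of $v_{ij}$ over the edges. Note that $\kappa_{\{j\}}=(n)_{k_j}r_{k_j}$.

For the empty diagram, $F_k(z)=(z)_k$, and induction on $|B|$ shows that every $\kappa_B$ vanishes. So, for any $\lambda$, we may replace $\prod F_{k_j}(z_j)$ in $\kappa_B$ by $\prod F_{k_j}(z_j)-\prod(z_j)_{k_j}$.

\emph{Step 3: a bound on $\kappa_B$.} Fix $B$ with $b=|B|\ge2$. Put
\[
L=n\ell\ge n^{0.74},\qquad k_B=\sum_{j\in B}k_j,\qquad w=\eps L/k_B\ge n^{0.019}.
\]
Cut $[0,k_B]$ into consecutive intervals of lengths $k_j$ $(j\in B)$, and call their midpoints $y_j$. Thus $|y_i-y_j|\ge(k_i+k_j)/2$. Without crossing a pole, move $z_j$ to the circle of radius $(1+2\eps)L+wy_j$.

On these circles, $|z_j-u-c(\square)|\ge\eps L$ and $|z_j-u|\le(1+4\eps)L$ for $0\le u\le k_j$. As $n/(\eps L)^2\le\eps$, it follows that
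\begin{equation}\label{eq:Fdiff}
\Big|\prod F_{k_j}(z_j)-\prod(z_j)_{k_j}\Big|\le L^{k_B}e^{O(\eps k_B)}\frac{k_Bn}{(\eps L)^2}.
\end{equation}
Also $|z_i-z_j|\ge w|y_i-y_j|$, so $|v_{ij}|\le4k_ik_j/|z_i-z_j|^2$. For $j\neq i$, every point $y$ of the $j$th interval satisfies $1\le|y-y_i|\le2|y_j-y_i|$. Comparison with an integral therefore gives
\begin{equation}\label{eq:log}
\sum_{j\ne i}\frac{k_j}{|y_i-y_j|}\le4\log n.
\end{equation}
Hence $\sum_{i<j}|v_{ij}|\le16k_Bw^{-2}\log n\le\eps k_B$. Every connected graph contains a spanning tree, so
\[
|U_B|\le e^{\eps k_B}\sum_{\text{trees }T\text{ on }B}\ \prod_{ij\in T}|v_{ij}|.
\]

The mean of $|z-z'|^{-2}$ over the circle $|z|=R$ is $1/\big|R^2-|z'|^2\big|$. Therefore
\[
\oint|v_{ij}|\frac{|dz_i|}{2\pi k_i}\le\frac{4k_j}{w|y_i-y_j|}.
\]
Root all the trees at the same vertex, and integrate from the leaves inwards. A tree is determined by the parent $j$ of each non-root vertex $i$. Summing over the parents with (\ref{eq:log}), each non-root vertex contributes at most $16\log n/w\le k_B/(\eps^2L)$. The integral over the root contributes at most $L$. Combining this with (\ref{eq:Fdiff}), and then using $(\eps k_B)^b\le b!\,e^{\eps k_B}$,
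\begin{equation}\label{eq:kappa}
|\kappa_B|\le L^{k_B}e^{O(\eps k_B)}\,n\Big(\frac{k_B}{\eps^2L}\Big)^b\le n\,b!\prod_{j\in B}\eps^{-3}L^{k_j-1}e^{O(\eps k_j)}.
\end{equation}

\emph{Step 4: summing over set partitions.} Consider the partitions of a $p$-element set into blocks of size at least 2. The sum over these of $\prod_Bn|B|!$ is $p!$ times the coefficient of $x^p$ in $\exp(nx^2/(1-x))$. Evaluating this series at $x=\sqrt{p/4n}\le\frac12$ bounds the sum by
\[
p^p(4n/p)^{p/2}e^{p/2}\le(4\sqrt{sn})^p\qquad(1\leq p\le m).
\]
Now sort the terms of (\ref{eq:cumulant}) by the union of their non-singleton blocks, apply (\ref{eq:kappa}), and divide by $\prod_j(n)_{k_j}$. Each $j$ in this union contributes at most
\[
4\eps^{-3}\sqrt{s/n}\,\ell^{k_j-1}e^{O(\eps k_j)}\le E_{k_j},
\]
and each other $j$ contributes $r_{k_j}$. This proves part i.

\emph{Step 5: one cycle.} Use (\ref{eq:contour}) with $m=1$, on the circle $|z|=(1+2\eps)L$. There $F_k(z)=(z)_ke^X$, where
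\[
X=\int_0^k\sum_i\Big(\frac1{z-u+b_i+1}-\frac1{z-u-a_i}\Big)du,\qquad|X|\le\frac{kn}{(\eps L)^2}\le\eps k.
\]
Write $e^X=1+X+O(|X|^2e^{|X|})$. The first term integrates to $0$. The last contributes $O(k\eps^{-4}n^2L^{k-3})e^{O(\eps k)}$. The middle term contributes exactly
\[
\frac1k\int_0^k\sum_i\big((a_i+u)_k-(u-b_i-1)_k\big)\,du.
\]
Each factor of $(a_i+u)_k$ is within $k$ of $a_i$. So replacing this product by $a_i^k$ costs at most $k^2(a_i+k)(L+k)^{k-2}$, and similarly for $b_i$. The total cost is $O(k^3nL^{k-2})e^{\eps k}$.

Since $k^3\le6\eps^{-3}e^{\eps k}$ and $L\le n$, both errors are $O(\eps^{-7}n^2L^{-3})L^ke^{O(\eps k)}$. Part ii follows because $n^2L^{-3}\le n^{-0.22}$.
\end{proof}

\subsection{I.B: Permutations of Large Support}

When $s$ exceeds the longest row and column, there is no room for the nested circles above. On the other hand, factors of size $e^{O(\sqrt s\log n)}$ are now harmless, which allows a different argument.

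\begin{thm}[Power sum bound for large support]\label{thm:large}
If $\lambda\vdash n$, and $\sigma$ has type $(k_1,\dots,k_m)$ with $s\ge n^{0.01}$, then
\[
|\hchi^\lambda(\sigma)|\le e^{O(\eps s)}\prod_j\bigg(P_{k_j}+\Big(\frac{n^{0.01}}{\sqrt s}\Big)^{k_j-1}\bigg).
\]
\end{thm}

\begin{example}
Let $4$ divide $n$, let $\lambda=(n/2,n/2)$, and let $\sigma$ be an involution without fixed points. Then $\chi^\lambda(\sigma)=\binom{n/2}{n/4}$, and both sides of the bound are $2^{-n/2+o(n)}$.
\end{example}

The proof needs two known formulae for $G(\mu,\lambda):=(|\lambda|)_{|\mu|}\dim(\lambda/\mu)/\dim\lambda$. The first is Naruse's hook formula, with excited diagrams encoded as in \cite[Sec. 3]{mpp}:
\begin{equation}\label{eq:naruse}
G(\mu,\lambda)=\sum_e\prod_{(i,j)\in\mu}\hook_\lambda(i+e_{ij},j+e_{ij}).
\end{equation}
The sum is over arrays $e$ of non-negative integers of shape $\mu$, weakly increasing along rows and columns, such that every $(i+e_{ij},j+e_{ij})$ lies in $\lambda$.

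The second is the generating function for hooks $(p|p')$, from \cite[Th. 2, Th. 6]{orv}. If $\nu$ has Frobenius coordinates $a_j,b_j$, then
\begin{equation}\label{eq:orv}
1+(U+V+3)\sum_{p,p'\ge0}\frac{G((p|p'),\nu)}{(U+1)_{p+1}(V+1)_{p'+1}}=\prod_j\Big(1+\frac{a_j+b_j+1}{U+1-a_j}\Big)\Big(1+\frac{a_j+b_j+1}{V+1-b_j}\Big).
\end{equation}

The idea of combining the branching rule with (\ref{eq:naruse}) and a slicing of the diagram comes from \cite{ott}. Here we bound the skew dimension by a monomial, and the remaining character by the reciprocal of the same monomial.

\begin{proof}[Proof of Theorem \ref{thm:large}]
Regard $\sigma$ as an element of $\mathfrak S_s$. The branching rule gives
\[
\hchi^\lambda(\sigma)=\sum_{\mu\vdash s,\ \mu\subseteq\lambda}\frac{G(\mu,\lambda)}{(n)_s}\chi^\mu(\sigma).
\]
There are $e^{O(\sqrt s)}$ terms, and $\sqrt s\log n\le\eps s$, so it suffices to bound one term. Fix $\mu=(p_1,\dots,p_\delta|p'_1,\dots,p'_\delta)$, so $\delta\le\sqrt s$. Set $R=\lceil n/(\eps^2\sqrt s)\rceil\le n$.

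\emph{Step 1: the skew dimension.} Let $\lambda^{[i]}$ be $\lambda$ with its first $i-1$ rows and columns removed. This removal does not change the remaining hook lengths. Restricting the arrays in (\ref{eq:naruse}) to the diagonal hooks of $\mu$ shows that
\[
G(\mu,\lambda)\le\prod_{i\le\delta}G((p_i|p_i'),\lambda^{[i]}).
\]
Apply (\ref{eq:orv}) to $\nu=\lambda^{[i]}$, with $U=\max(a_i,R)$ and $V=\max(b_i,R)$. The hooks contained in $\nu$ give positive terms on the left, and the others are absent. On the right, at most $2n/R$ indices have $a_j>U/2$, and for each of these the first factor is at most $n+1$. The first factors for the other indices multiply to at most $e^{2n/R}$. The second factors behave in the same way. Hence
\[
G((p_i|p_i'),\lambda^{[i]})\le(U)_{p_i}(V)_{p'_i}\,e^{O((n/R)\log n)},
\]
and $\delta(n/R)\log n\le\eps s$.

List the $2\delta$ Frobenius coordinates of $\mu$ as $p_\omega$, and the corresponding coordinates of $\lambda$ as $A_\omega$. Call $\omega$ \emph{long} if $A_\omega\ge R$. Let $g$ be the sum of $p_\omega$ over the long indices, and $u$ the sum over the others. Since $g+u\leq s$, we have shown that
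\[
\frac{G(\mu,\lambda)}{(n)_s}\le e^{O(\eps s)}\,\frac{\prod_{\omega\text{ long}}(A_\omega)_{p_\omega}}{(n)_g}\cdot\frac{R^u}{(n-g)_u}.
\]
Set $x_\omega=A_\omega/n$ for long $\omega$, and $x_\omega=R/(\eps n)$ otherwise.

Consider independent trials in which each long $\omega$ has probability $x_\omega$, and one extra outcome takes the remaining probability. The first fraction, divided by $\prod_{\omega\text{ long}}x_\omega^{p_\omega}$, is the probability of the counts $A_\omega-p_\omega$ in $n-g$ trials divided by the probability of the counts $A_\omega$ in $n$ trials. The latter counts are the most likely among at most $(n+1)^{2\delta}$ possibilities. So this ratio is at most $(n+1)^{2\delta}$.

For the second fraction, $(n-g)_u\ge(\eps n)^u$ if $s\le n/2$. Otherwise $(n-g)_u\ge u!\ge(\eps n)^ue^{-2\eps s}$. Altogether,
\begin{equation}\label{eq:monomial}
\frac{G(\mu,\lambda)}{(n)_s}\le e^{O(\eps s)}\prod_\omega x_\omega^{p_\omega}.
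\end{equation}

\emph{Step 2: the character of $\mu$.} The hook characters at a permutation with cycle lengths $\rho$ satisfy
\[
\sum_{p+p'+1=|\rho|}\chi^{(p|p')}(\rho)X^pY^{p'}=\frac{\prod_{k\in\rho}(X^k-(-Y)^k)}{X+Y}.
\]
Let $x,y>0$. Expand $1/(X+Y)$ in powers of $Y/X$ if $x\ge y$, and in powers of $X/Y$ otherwise. Comparing coefficients gives
\[
|\chi^{(p|p')}(\rho)|\,x^py^{p'}\le\frac{\prod_{k\in\rho}(x^k+y^k)}{\max(x,y)}.
\]
By Giambelli's formula, $\chi^\mu(\sigma)$ is a signed sum of products of $\delta$ hook characters. The sum runs over the $\delta!$ ways of matching the arms of $\mu$ with its legs, and the ways of distributing the cycles of $\sigma$ among the resulting hooks. Every $x_\omega$ is at least $1/n$, so
\begin{equation}\label{eq:giambelli}
|\chi^\mu(\sigma)|\prod_\omega x_\omega^{p_\omega}\le\delta!\,n^\delta\prod_j\sum_\omega x_\omega^{k_j}.
\end{equation}

To finish, combine (\ref{eq:monomial}) with (\ref{eq:giambelli}). Note that $\delta!\,n^\delta=e^{O(\eps s)}$, and that for $k\ge2$,
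\[
\sum_\omega x_\omega^k\le P_k+2\sqrt s\Big(\frac2{\eps^3\sqrt s}\Big)^k\le P_k+\Big(\frac{n^{0.01}}{\sqrt s}\Big)^{k-1}.\qedhere
\]
\end{proof}

\subsection{I.C: Diagrams Close to a Row or a Column}

Call $\lambda$ \emph{shallow} if $h\ge1-(\log n)^{-2}$, and \emph{deep} otherwise. A shallow diagram may need order $n\log n$ steps to mix, so for these diagrams even $e^{O(\eps s)}$ is too large an error. A direct calculation does better.

\begin{thm}[Shallow diagrams]\label{thm:shallow}
Let $\lambda$ be shallow. Then every $\sigma$ satisfies
\[
|\hchi^\lambda(\sigma)|\le h^{s(1-C/\log^2n)}.
\]
For $\sigma$ of fixed type, $\hchi^\lambda(\sigma)=\pm h^{s(1+O(1/\log^2n))}$, with implied constant depending on the type. The sign is $+$ if $\lambda_1>\lambda_1'$, and $\sgn\sigma$ otherwise.
\end{thm}

\begin{proof}
After conjugating if necessary, $\lambda=(n-r,\nu)$ with $\nu\vdash r$ and $h=1-r/n$. We may assume $r\ge1$. Expanding the Jacobi--Trudi determinant along its first row gives
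\begin{equation}\label{eq:jt}
\chi^\lambda(\sigma)=\sum_{S}(-1)^{r-|S|}\chi^{\nu/(1^{r-|S|})}(\sigma|_S),
\end{equation}
summed over the $\sigma$-invariant sets $S$ of size at most $r$. Each term has absolute value at most $\dim\nu$. By the hook length formula, for $N\ge2r$,
\[
\dim(N-r,\nu)=\binom Nr\dim\nu\cdot\psi(N),\qquad\psi(N)=\prod_{j\le\nu_1}\Big(1+\frac{\nu'_j}{N-r-j+1}\Big)^{-1}.
\]
Here $\psi$ is increasing and $\psi(n)=1-o(1)$.

First suppose $s\le0.9n$, and put $x=r/(n-s-r)=O(r/n)$. The sets $S$ consisting of fixed points contribute exactly $\dim(n-s-r,\nu)$ to (\ref{eq:jt}). Since $\binom{n-s}{r-j}\le x^j\binom{n-s}r$, the number of other sets $S$ is at most
\begin{equation}\label{eq:count}
\binom{n-s}r\frac{\prod_j(1+x^{k_j})-1}{1-x}.
\end{equation}
Hence
\[
\hchi^\lambda(\sigma)=\prod_{j=0}^{s-1}\Big(1-\frac r{n-j}\Big)\cdot\Big(\frac{\psi(n-s)}{\psi(n)}+E\Big),\qquad|E|\le2(e^{sx^2}-1).
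\]
This is at most $h^se^{2sx^2}$ in absolute value, and it equals $h^se^{O(r^2/n^2)}$ for fixed $s$. Both claims follow in this range, because $r^2/n^2\le\log(1/h)/\log^2n$.

If $s>0.9n$, delete points from the cycles of $\sigma$, making them fixed, until the support size lies in $(0.9n-2,0.9n]$. Invariant sets remain invariant. So (\ref{eq:count}) shows that (\ref{eq:jt}) has at most $\binom nr(0.1+o(1))^r$ terms. Therefore $|\hchi^\lambda(\sigma)|\le e^{-2r}\le h^n\le h^s$.
\end{proof}

\section{Part II: Convergence of Tensor Product Chains}

\subsection{Notation}

For a representation $V$ with character ratio $\varphi$, let $M_V(\nu)$ be the proportion of $\dim V$ taken by the $\nu$-isotypic component. Then
\[
K_V^t(\mu,\cdot)=M_{\mu\otimes V^{\otimes t}}=M_{V^{\otimes t}}K_\mu.
\]
Since $K_\mu$ preserves $\pi$, the trivial representation is a worst starting state, and
\[
d_V(t)=\|M_{V^{\otimes t}}-\pi\|_{TV}.
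\]
A sequence of chains has \emph{cutoff} at $t_n\to\infty$ if $d(\lfloor(1-\eta)t_n\rfloor)\to1$ and $d(\lceil(1+\eta)t_n\rceil)\to0$ for every fixed $\eta\in(0,1)$.

For a type $\rho$ with conjugacy class $C_\rho$, set
\[
Z_\rho(\nu)=\sqrt{|C_\rho|}\,\hchi^\nu(\rho),\qquad\theta_\rho=\sqrt{|C_\rho|}\,\varphi(\rho).
\]
Write $Z_k$, $\theta_k$ and $\varphi(k)$ when $\rho=(k)$. The $Z_\rho$ are an orthonormal basis of $L^2(\pi)$, and (see \cite[Sec. 3]{ful08})
\begin{equation}\label{eq:fourier}
\frac{M_V}\pi=\sum_\rho\theta_\rho Z_\rho,\qquad\mathbb E_{M_V}Z_\rho=\theta_\rho,\qquad\mathbb E_{M_V}Z_kZ_l=\frac{\sum_{\sigma\in C_k,\tau\in C_l}\varphi(\sigma\tau)}{\sqrt{|C_k||C_l|}}.
\end{equation}

We use Kerov's central limit theorem in the form given by \cite{hora}\cite[Sec. 6]{io}. Under $\pi$, jointly for any finite set of types,
\begin{equation}\label{eq:kerov}
Z_\rho\to\prod_{k\ge2}\frac{\mathrm{He}_{m_k}(\xi_k)}{\sqrt{m_k!}}\quad\mbox{in distribution}.
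\end{equation}
Here $m_k$ is the number of $k$-cycles in $\rho$, the $\xi_k$ are independent standard Gaussians, and the Hermite polynomials are defined by $\sum_m\mathrm{He}_m(\xi)x^m/m!=e^{x\xi-x^2/2}$. As usual, $\erf(x)=\mathbb P\{|\xi_2|\le\sqrt2x\}$.

\subsection{II.A: Products of Irreducible Characters}

Suppose we are given, for each $n$, a list $\lambda^1,\dots,\lambda^t$ of partitions of $n$, where $t$ may depend on $n$. Let $\varphi=\prod_i\hchi^{\lambda^i}$ be the character ratio of their tensor product. Below, $e^{o(k)}$ means a factor at most $e^{\eta_nk}$, with $\eta_n\to0$ independent of $k$, and $o(s)$ is uniform in the same sense.

\begin{defn}[Admissible lists]
A partition $\lambda\vdash n$ is \emph{thick} if $r_3(\lambda)<n^{-0.76}$. A list is \emph{admissible} unless exactly one of its entries is thick.
\end{defn}

For instance, a diagram with $O(\sqrt n)$ rows and columns is thick, and a diagram with a row or column of length at least $n^{3/4}$ is not. A list of $t\ge2$ equal partitions is always admissible.

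Let $I$ index the deep entries of the list, and let $H$ be the product of $h(\lambda^i)$ over the shallow entries. Writing $\ell_i=\ell(\lambda^i)$ and $q_i=q(\lambda^i)$, set
\[
\Lambda=H\prod_{i\in I}\ell_i,\qquad Q=H^3\prod_{i\in I}q_i,\qquad\mbox{so that}\quad\Lambda^3\le Q\le\Lambda^2.
\]

\emph{Assume for the rest of Section II.A that $\Lambda\ge n^{-2}$.} Then $|I|\le2\log^3n$ and $H^{1/\log^2n}\to1$. Hence the error factors of Part I, multiplied over the whole list, are $e^{o(s)}$. In particular, (\ref{eq:rk}) and Theorem \ref{thm:shallow} give, for fixed $k\ge3$,
\begin{equation}\label{eq:phik}
|\varphi(2)|\le(1+o(1))\sqrt Q,\qquad|\varphi(k)|\le(1+o(1))Q\Lambda^{k-3}.
\end{equation}
By (\ref{eq:r3}), a thick partition has $q\le2n^{-0.76}$, and any other has $r_3=(1+O(\eps))q$. Therefore
\begin{equation}\label{eq:dichotomy}
\begin{array}{ll}
\varphi(3)=(1+o(1))Q&\mbox{if no entry is thick};\\
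Q\le4n^{-1.52}&\mbox{if at least two entries are thick.}
\end{array}
\end{equation}

\begin{lem}[Factorisation and tail bound]\label{lem:tail}
Suppose $\Lambda\ge n^{-2}$, $n^{3/2}Q=O(1)$, and $\sqrt n\Lambda\le c$ for a constant $c>0$. Put $y_k=n^{k/2}\varphi(k)$.
\begin{enumerate}[label=\roman*.]
\item For $\sigma$ of fixed type, $n^{s/2}\varphi(\sigma)=\prod_jy_{k_j}+o\big(\prod_j(1+|y_{k_j}|)\big)$.
\item If $c<1$ and $y_2=O(1)$, then the sum of $\varphi(\sigma)^2$ over all $\sigma$ of support size $s$ is $O(c^{s/2})$, uniformly in $s$ and $n$.
\end{enumerate}
\end{lem}

\begin{proof}
All products over $i$ below run over $I$.

\emph{Small support.} Let $k\le s\le n^{0.72}$, so $\zeta=n^{-0.496}\sqrt s\le n^{-0.136}$. With $E_k$ as in Theorem \ref{thm:small}, define $Y_k$ and $\Delta_k$ by
\[
Y_k=n^{k/2}H^k\prod_i|r_k(\lambda^i)|,\qquad Y_k+\Delta_k=n^{k/2}H^k\prod_i\big(|r_k(\lambda^i)|+E_k(\lambda^i)\big).
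\]
Then $Y_k=(1+o(1))|y_k|$ for fixed $k$, and (\ref{eq:rk}) gives $Y_k=O(c^k)e^{o(k)}$ for $k\ge3$. We claim that
\begin{equation}\label{eq:Delta}
\Delta_k\le n^{-0.1}\sqrt s\,c^ke^{o(k)}.
\end{equation}
Since $\Delta_k$ increases with each $|r_k(\lambda^i)|$, we may replace these by their bounds (\ref{eq:rk}). Put $x_i=q_i^{1/3}$, so $n^{-0.26}\le\ell_i\le x_i\le1$. For $k\ge3$,
\[
\Delta_k\le e^{o(k)}c^{k-3}n^{3/2}H^3\prod_ix_i^2\cdot\Big(\prod_i(x_i+\zeta)-\prod_ix_i\Big).
\]
Separating the terms linear in $\zeta$, the bracket is at most $|I|\zeta n^{0.26}\prod_ix_i+|I|^2\zeta^2$. Also $H^3\prod x_i^3=Q$ and $H^3\prod x_i^2\le Q^{2/3}$. So
\[
\Delta_k\le e^{o(k)}c^k\,O\big(|I|\zeta n^{0.26}+|I|^2\zeta^2\sqrt n\big)\le e^{o(k)}c^k\,O\big(|I|^2n^{-0.132}\sqrt s\big).
\]
For $k=2$, use $\zeta\ell_i\le\zeta n^{0.13}\sqrt{q_i}$ and $\zeta n^{0.13}\le n^{-0.006}$ to get
\[
\Delta_2=O(n\sqrt Q)\big((1+\zeta n^{0.13})^{|I|}-1\big)=O\big(|I|n^{-0.116}\sqrt s\big).
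\]
This proves (\ref{eq:Delta}).

Now multiply Theorem \ref{thm:small}.i over $i\in I$. The result is
\[
n^{s/2}H^s\,\Big|\gamma^{|I|}\prod_i\hchi^{\lambda^i}(\sigma)-\prod_i\prod_jr_{k_j}(\lambda^i)\Big|\le\prod_j(Y_{k_j}+\Delta_{k_j})-\prod_jY_{k_j}.
\]
Together with Theorem \ref{thm:shallow} for the shallow entries, this proves part i. When $y_2=O(1)$, it also proves that
\begin{equation}\label{eq:W}
n^s\varphi(\sigma)^2\le e^{o(s)}\prod_jW_sc^{2k_j}
\end{equation}
for $s\le n^{0.72}$, with $W_s=O(1+n^{-0.2}s)$.

\emph{Large support.} Let $s>n^{0.72}$. Put $z=n^{-0.35}$ and $Q'=H^3\prod_i(\sqrt{q_i}+z)^2$. Since $z\le\ell_i$, (\ref{eq:Pq}) gives
\[
P_2(\lambda^i)+z\le\sqrt{q_i}+z,\qquad P_k(\lambda^i)+z^{k-1}\le\ell_i^{k-3}(\sqrt{q_i}+z)^2\quad(k\ge3).
\]
So Theorems \ref{thm:large} and \ref{thm:shallow} give (\ref{eq:W}) with $W_s=O(n^2Q'+n^3Q'^2)$.

If at least three indices have $q_i<n^{-0.6}$, then $Q'=O(n^{-1.8})$. Otherwise, consider $Q'/Q=\prod_i(1+z/\sqrt{q_i})^2$. The indices with $q_i\ge n^{-0.6}$ contribute $1+o(1)$ in total. There are at most two others, and each contributes $O(n^{0.08})$, since $q_i\ge n^{-0.78}$. In both cases $Q'=O(n^{-1.34})$, so $W_s=O(n^{0.66})$.

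\emph{Summation.} Thus (\ref{eq:W}) holds for every $s$, with $W_s=O(1)+o(s)$. At most $n^s/\prod_kk^{m_k}m_k!$ permutations have $m_k$ cycles of length $k$ for each $k\ge2$. Writing $\prod_jc^{2k_j}=c^s\prod_jc^{k_j}$, the sum in part ii is at most
\[
e^{o(s)}c^s\exp\Big(W_s\sum_{k\ge2}\frac{c^k}k\Big)=c^se^{O(1)+o(s)}=O(c^{s/2}).\qedhere
\]
\end{proof}

\subsection{II.B: The Distance from a Kronecker Product to the Plancherel Measure}

For a list as above, write $M=M_{\lambda^1\otimes\dots\otimes\lambda^t}$, and set
\[
\Theta=\Big(\sum_{k=2}^n\theta_k^2\Big)^{1/2},\qquad\Xi=\sum_{\sigma\in\sn}\varphi(\sigma)^2=\Big\|\frac M\pi\Big\|^2_{L^2(\pi)}\ge1+\Theta^2.
\]
Informally, the next theorem says that $M$ differs from $\pi$ only by shifting each of the Gaussian coordinates $Z_k$ by $\theta_k$.

\begin{thm}[Kronecker products are Gaussian shifts of $\pi$]\label{thm:kronecker}
Uniformly over admissible lists, as $n\to\infty$,
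\begin{equation}\label{eq:main}
\|M-\pi\|_{TV}=\erf\Big(\frac\Theta{\sqrt8}\Big)+o(1)=\erf\Big(\sqrt{\frac{\log\Xi}8}\Big)+o(1).
\end{equation}
Moreover, along any sequence of admissible lists:
\begin{enumerate}[label=\roman*.]
\item if $\theta_2\to0$ and $\theta_3\to0$, then $\Theta\to0$;
\item if $|\theta_2|+|\theta_3|\to\infty$, then $|Z_2|+|Z_3|\to\infty$ in probability under $M$;
\item if $\Theta$ is bounded, then $\log(M/\pi)-\sum_k\theta_kZ_k+\Theta^2/2\to0$ in probability under $\pi$.
\end{enumerate}
\end{thm}

The lower bounds below extend the second moment argument of \cite{ful08}. Finding a profile by truncating the spectral expansion follows \cite{tey20,no}. A log-normal density built from cycle statistics is familiar from small subgraph conditioning \cite{janson}.

\begin{proof}
It suffices to show that every sequence of admissible lists has a subsequence along which all the claims hold. So we may assume that $n^{3/2}Q$, $\sqrt n\Lambda$ and each $\theta_k$ converge in $[-\infty,\infty]$. Write $c_0=\lim\sqrt n\Lambda$ and $\vartheta_k=\lim\theta_k$. We may also assume that $\Lambda<n^{-2}$ either always (Case 0) or never (Cases 1--4).

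\emph{Case 0: $\Lambda<n^{-2}$.} Each entry contributes a factor of at least $n^{-0.26}$ to $\Lambda$. So some initial segment of the list has $n^{-2}\le\Lambda\le n^{-1.74}$, and hence $Q\le n^{-3.48}$. For this segment, every $y_k\to0$ by (\ref{eq:phik}). Lemma \ref{lem:tail}, which does not require admissibility, then gives $\Xi\to1$. Further entries can only decrease $\Xi$. So $\Xi\to1$ and $\Theta\to0$ for the whole list, and all the claims follow.

\emph{Case 1: $n^{3/2}Q\to\infty$.} By admissibility and (\ref{eq:dichotomy}), no entry is thick, and $\theta_3^2\sim n^3Q^2/3\to\infty$. For a deep entry and bounded $s$, the errors in Theorem \ref{thm:small} satisfy $E_3=O(\eps q)$ and $E_2=O(\eps\sqrt q)$. With Theorem \ref{thm:shallow} and (\ref{eq:phik}), this gives
\[
\varphi(3,3)=(1+o(1))\varphi(3)^2,\qquad\varphi(2,2)=O(Q),\qquad\varphi(5)=O(Q^{5/3}).
\]
There are $O(n^5)$ pairs of 3-cycles sharing one point, and their products are 5-cycles. There are $O(n^4)$ pairs sharing two points, with products of type $(3)$ or $(2,2)$. There are $O(n^3)$ pairs sharing three points. So (\ref{eq:fourier}) gives
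\[
\Var_MZ_3=o(\theta_3^2)+O(n^2Q^{5/3}+nQ+1)=o(\theta_3^2).
\]
Thus $Z_3\to\infty$ in probability under $M$, whereas $Z_3$ has mean 0 and variance 1 under $\pi$. All three expressions in (\ref{eq:main}) tend to 1, and claim ii holds.

\emph{Case 2: $n^{3/2}Q=O(1)$ and $|\theta_2|\to\infty$.} Here $\sqrt n\Lambda$ is bounded, because $\Lambda^3\le Q$. Lemma \ref{lem:tail}.i gives $\varphi(2,2)=(1+o(1))\varphi(2)^2$. Hence
\[
\Var_MZ_2=o(\theta_2^2)+O(nQ+1)=o(\theta_2^2),
\]
and we conclude as in Case 1.

In the remaining two cases, $n^{3/2}Q$ and $\theta_2$ are bounded. By (\ref{eq:phik}), every $\vartheta_k$ is finite, so claim ii is vacuous. Lemma \ref{lem:tail}.i gives, for each fixed type $\rho$,
\begin{equation}\label{eq:limit}
\theta_\rho\to\prod_k\frac{\vartheta_k^{m_k}}{\sqrt{m_k!}},\qquad\varphi(\rho)=O(n^{-s/2}).
\end{equation}

\emph{Case 3: $c_0\ge1$.} Now $n^{3/2}Q\ge1-o(1)$, so again no entry is thick. The numbers $q_i/\ell_i^3$ are at least 1, and their product $Q/\Lambda^3$ is bounded. Since $q_i\ge\frac12n^{-0.76}$, this forces $\ell_i>n^{-0.26}$, that is, $\ell_i=h(\lambda^i)$. For odd $k$ there is no cancellation in Theorem \ref{thm:small}.ii, and no sign in Theorem \ref{thm:shallow}. So $\varphi(k)\ge(1-o(1))\Lambda^k$, and
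\[
\vartheta_k^2\ge1/k\qquad\mbox{for all odd }k\ge3.
\]
In particular $\Theta\to\infty$ and $\Xi\to\infty$, and claims i and iii are vacuous.

It remains to show that the distance tends to 1. Fix $k$ and $l$. There are $O(n^{k+l-j})$ pairs $(\sigma,\tau)\in C_k\times C_l$ sharing $j\ge1$ points. The product $\sigma\tau$ moves all $k+l-2j$ unshared points. If it fixes a shared point $x$, then $\tau(x)=\sigma^{-1}(x)$ is also shared. So it fixes all the shared points only when $\tau=\sigma^{-1}$. By (\ref{eq:limit}), the overlapping pairs with $\tau\ne\sigma^{-1}$ contribute $O(n^{-1/2})$ to $\mathbb E_MZ_kZ_l$. Hence
\[
\mathbb E_MZ_kZ_l\to\vartheta_k\vartheta_l+1_{k=l}.
\]
Fix $J\geq3$ and put $v=\sum_{k\le J}\vartheta_k^2$. The statistic $\sum_{k\le J}\vartheta_kZ_k$ has mean 0 and variance $v$ under $\pi$. Under $M$, its mean and variance are both $v+o(1)$. Chebyshev's inequality gives $\|M-\pi\|_{TV}\ge1-8/v-o(1)$, and $v\to\infty$ as $J\to\infty$.

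\emph{Case 4: $c_0<1$.} Choose $c\in(c_0,1)$. By Lemma \ref{lem:tail}.ii, the types of support size greater than $J$ contribute $O(c^{J/2})$ to $\sum_\rho\theta_\rho^2$, uniformly in $n$. So (\ref{eq:limit}) gives
\[
\Theta^2\to v:=\sum_k\vartheta_k^2<\infty,\qquad\Xi\to e^v.
\]
The same tail bound allows us to truncate the series $M/\pi=\sum\theta_\rho Z_\rho$ and $\sum\theta_kZ_k$, with uniformly small error in $L^2(\pi)$. Applying (\ref{eq:kerov}) to the truncations shows that, under $\pi$,
\[
\Big(\frac M\pi,\ \sum_k\theta_kZ_k\Big)\to\big(e^{X-v/2},\ X\big)\quad\mbox{in distribution},\qquad X=\sum_k\vartheta_k\xi_k.
\]
This proves claim iii. The densities are bounded in $L^2(\pi)$, hence uniformly integrable, so
\[
\|M-\pi\|_{TV}\to\tfrac12\mathbb E\big|e^{X-v/2}-1\big|=\erf\big(\sqrt{v/8}\big).
\]
Finally, suppose $\vartheta_2=\vartheta_3=0$. Then $n^{3/2}Q\to0$ by (\ref{eq:dichotomy}), so every $\vartheta_k=0$ by (\ref{eq:phik}). This proves claim i.
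\end{proof}

\begin{rem*}
The proof shows how to evaluate $\Theta$ when $\theta_2$ and $\theta_3$ are bounded and $\sqrt n\Lambda\to c_0$. If $c_0\ge1$, then $\Theta\to\infty$. If $c_0<1$, then limits may be taken term by term in $\sum\theta_k^2$. If $c_0=0$, then only $k=2$ and $k=3$ survive, by (\ref{eq:phik}).
\end{rem*}

\begin{example}[Kronecker coefficients]
Let $\lambda$ and $\mu$ have $O(\sqrt n)$ rows and columns. Both are thick, so $\theta_3\to0$. Since $\binom n2r_2$ is the sum of the contents, $x:=r_2(\lambda)r_2(\mu)$ is $O(1/n)$. So, for all $\nu$ outside a set of Plancherel measure $o(1)$, the multiplicity of $\nu$ in $\lambda\otimes\mu$ is
\[
(1+o(1))\,\frac{\dim\lambda\,\dim\mu\,\dim\nu}{n!}\exp\left(\binom n2\Big(x\,r_2(\nu)-\frac{x^2}2\Big)\right).
\]
\end{example}

\subsection{II.C: The Chain of an Irreducible Representation}

Specialising to equal factors gives the first result of the introduction. In (\ref{eq:tstar}), a term with $r_k(\lambda)=0$ is read as $0$.

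\begin{thm}[Profile and cutoff for all irreducible representations]\label{thm:irred}
Uniformly over $\lambda\vdash n$ and $t\ge2$, as $n\to\infty$,
\[
d_\lambda(t)=\erf\Bigg(\sqrt{\frac18\sum_{k=2}^n|C_k|r_k(\lambda)^{2t}}\Bigg)+o(1)=\erf\Bigg(\sqrt{\frac18\log\sum_{\sigma\in\sn}\hchi^\lambda(\sigma)^{2t}}\Bigg)+o(1).
\]
For $t\le1$, $d_\lambda(t)=1-o(1)$. If $\dim\lambda>1$ and $\omega_n\to\infty$, then
\[
d_\lambda(t)\to\begin{cases}1&\mbox{if }t\le t_\lambda(1-\omega_n/\log n);\\0&\mbox{if }t\ge t_\lambda(1+\omega_n/\log n)\mbox{ and }t\ge2.\end{cases}
\]
\end{thm}

\begin{proof}
The first formula is (\ref{eq:main}) for $t$ copies of $\lambda$. For $t\le1$, the distribution is a point mass, and $\max_\nu\pi(\nu)\to0$ because the limit of $Z_2$ in (\ref{eq:kerov}) has no atoms.

Now let $t\ge2$. By the definition of $t_\lambda$, the larger of $n|r_2|^t$ and $n^{3/2}|r_3|^t$ is at least $e^{\omega_n}$ in the first range of $t$, and at most $e^{-\omega_n}$ in the second. So $\Theta\to\infty$ in the first range. In the second, $\Theta\to0$ by Theorem \ref{thm:kronecker}.i.
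\end{proof}

Note that the second formula for $d_\lambda(t)$ makes the total variation distance a universal function of the $L^2$ distance.

In the examples below, the character ratios come from Theorem \ref{thm:small}.ii or from sums of contents, and $\Theta$ is evaluated by the remark in Section II.B.

\begin{example}[Two rows, and a hook]\label{ex:tworow}
For $\lambda=(n/2,n/2)$, the ratios $r_2$ and $r_3$ are $\frac12$ and $\frac14$, up to $O(n^{-0.2})$. Transpositions dominate, the cutoff is at $\log_2n$, and
\[
d_\lambda(t)=\erf(n2^{-t}/4)+o(1).
\]
For the self-conjugate hook, $r_2=0$ and $r_3=\frac14+O(n^{-0.2})$. Now 3-cycles dominate, the cutoff is at $\frac34\log_2n$, and
\[
d_\lambda(t)=\erf\big(n^{3/2}4^{-t}/\sqrt{24}\big)+o(1).
\]
Both representations have dimension $2^{n+O(\log n)}$. So the exponential order of the dimension does not determine the mixing time.
\end{example}

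\begin{example}[One long row]
Let $\lambda_1=\alpha n$, with $\alpha$ bounded away from 0 and 1, and let all other rows and all columns be $O(\sqrt n)$. If $\sqrt n\alpha^t\to c$, then $\theta_k^2\to c^{2k}/k$, so cycles of every length contribute:
\[
d_\lambda(t)\to\begin{cases}\erf\Big(\sqrt{\frac18\big(\log\frac1{1-c^2}-c^2\big)}\Big)&\mbox{if }c<1;\\1&\mbox{if }c\ge1.\end{cases}
\]
\end{example}

\begin{example}[Tensor squares]
Let $\lambda$ be an $a\times b$ rectangle of bounded aspect ratio, so $|r_2|=|b-a|/(n-1)$. Then
\[
d_\lambda(2)=\erf\Big(\frac{(b-a)^2}{4ab}\Big)+o(1),\qquad d_\lambda(3)=o(1).
\]
In general, $d_\lambda(2)\to0$ if and only if $r_2=o(n^{-1/2})$ and $r_3=o(n^{-3/4})$. This includes squares and staircases.
\end{example}

\begin{rem*}
Applying Theorem \ref{thm:kronecker} to the list $\mu,\lambda,\dots,\lambda$ gives the distance after $t\ge2$ steps from any given starting state $\mu$, except when $\mu$ is thick and $\lambda$ is not. We do not determine the distance from those starting states.
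\end{rem*}

\subsection{II.D: The Chain of an Arbitrary Representation}

For a probability distribution $w$ on the partitions of $n$, let $K_w=\sum_\lambda w(\lambda)K_\lambda$. Taking $w=M_V$ gives $K_V$. Restricting to a subgroup and inducing back is the same as tensoring with the permutation representation on its cosets. So the chains $K_w$ include the restriction-then-induction chains of \cite{ful04} for all subgroups of $\sn$, and their mixtures in \cite{pang}.

Sample $\lambda^1,\lambda^2,\dots$ independently from $w$, and define
\[
T=\min\Big\{t\ge1:\ \prod_{i\le t}|r_2(\lambda^i)|\le n^{-1}\mbox{ and }\prod_{i\le t}|r_3(\lambda^i)|\le n^{-3/2}\Big\}.
\]

\begin{thm}[Criterion for cutoff]\label{thm:general}
For each $n$, let $w_n$ be a probability distribution on the partitions of $n$, and let $t_n\to\infty$. The chains $K_{w_n}$ have cutoff at $t_n$ if and only if $T/t_n\to1$ in probability.
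\end{thm}

\begin{example}[A representation without cutoff]
For even $n$, let $w_n$ give mass $1/\lceil\log n\rceil$ to the self-conjugate partition $(n/2,2,1^{n/2-2})$, and the remaining mass to $(n/2,n/2)$. These masses are rational, so they come from a representation.

As in Example \ref{ex:tworow}, the condition on $r_3$ is first met at time $\frac34\log_2n+O(1)$. The condition on $r_2$ is met at time $\log_2n+O(1)$, or when the self-conjugate partition first appears, whichever is earlier. So $T/\log n$ has a non-constant limit in distribution. There is no cutoff, although each of the two constituents has one.
\end{example}

\begin{proof}[Proof of Theorem \ref{thm:general}]
For $k=2,3$, put
\[
S_k(t)=-\frac2k\sum_{i\le t}\log|r_k(\lambda^i)|\in[0,\infty],\qquad S=\min(S_2,S_3).
\]
Then $T$ is the first time that $S\ge\log n$. After $t$ steps from the trivial representation, the distribution of the chain is the expectation of $M_{\lambda^1\otimes\dots\otimes\lambda^t}$. Write $d(t)$ for its distance to $\pi$.

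Assume either one of the two conditions in the theorem. We derive inequalities which show that the other holds too.

First, the probability $p$ that $\lambda^1$ is thick satisfies $pt_n\to0$. If not, then along a subsequence there are at least three thick entries among the first $\lfloor t_n/2\rfloor$, with probability bounded away from 0. By (\ref{eq:rk}), a thick partition has $|r_2|=O(n^{-0.38})$ and $|r_3|=O(n^{-0.76})$. So on this event $T\le t_n/2$, the list is admissible, and $\theta_2,\theta_3\to0$. Theorem \ref{thm:kronecker} and convexity of the distance then keep $d(\lfloor t_n/2\rfloor)$ bounded away from 1. This contradicts both conditions.

So, for $t=O(t_n)$, the random list is admissible with probability $1-o(1)$. Put $\omega=\sqrt{\log n}$. We claim that
\begin{equation}\label{eq:sandwich}
\mathbb P\{S(t)\le\log n-\omega\}-o(1)\le d(t)\le\mathbb P\{S(t)<\log n+\omega\}+o(1).
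\end{equation}
The upper bound follows from Theorem \ref{thm:kronecker}.i and convexity. For the lower bound, fix $A$. By Theorem \ref{thm:kronecker}.ii, every admissible list with $S(t)\le\log n-\omega$ gives mass $1-o(1)$ to the set $\{|Z_2|+|Z_3|\ge A\}$, uniformly over such lists. This set has Plancherel measure at most $4/A^2$, and $A$ is arbitrary.

By (\ref{eq:sandwich}) or by the definition of $T$, either condition implies that $S(\lceil2t_n\rceil)\ge\frac12\log n$ with probability $1-o(1)$. Fix $\eta>0$, and put $b=\lceil\eta t_n\rceil$ and $J=\lceil3/\eta\rceil$. Each $S_k$ has independent, identically distributed, non-negative increments, so
\[
\mathbb P\{S_k(b)<\omega\}^J\le\mathbb P\{S_k(Jb)<J\omega\}\to0.
\]
Hence, over any given $b$ consecutive steps, both $S_2$ and $S_3$ gain at least $\omega$ with probability $1-o(1)$. With (\ref{eq:sandwich}), this gives, for $t=O(t_n)$,
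\[
\mathbb P\{T>t+b\}\le d(t)+o(1),\qquad d(t+b)\le\mathbb P\{T>t\}+o(1).
\]
Since $\eta$ is arbitrary, each condition in the theorem implies the other.
\end{proof}

\end{document}
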